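# The endpoint Sobolev inequality for uncentered maximal functions, arbitrary convex bodies and arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the uncentered Hardy–Littlewood maximal operator over Euclidean balls satisfies $\|\nabla\widetilde Mf\|_1\le C_d\|\nabla f\|_1$ in every dimension. The same bound holds for the centered and uncentered local maximal operators on every open set, with a constant independent of the set. On $\mathbb R^d$ it holds for both operators over every convex body, including centered cubes. We also answer the endpoint question of Ramos, Saari and Weigt on local fractional maximal functions. The main tool is an approximation of any BV function by monotone functions, with errors summable over all dyadic cubes.

## 1. Introduction

Throughout, $d\ge2$, $B_R=B(0,R)$, and $f_S$ is the mean of $f$ over $S$. For an open set $\Omega\subset\mathbb R^d$ put
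$$M_\Omega f(x)=\sup_{B(x,r)\subset\Omega}|f|_{B(x,r)},\qquad \widetilde M_\Omega f(x)=\sup_{x\in B(z,r)\subset\Omega}|f|_{B(z,r)}.$$
For a compact convex set $K$ with $B_\kappa\subset K\subset\overline B_1$, define $M_K$ and $\widetilde M_K$ on $\mathbb R^d$ in the same way, with $z+rK$ in place of $B(z,r)$.

### Previous results

Kinnunen [Ki] and Kinnunen–Lindqvist [KL] proved $\|\nabla M_\Omega f\|_p\lesssim\|\nabla f\|_p$ for $p>1$. Hajłasz and Onninen [HO] asked about $p=1$. On the real line the answer is positive, by Tanaka [Ta] and Aldaz–Pérez Lázaro [AP1] (uncentered) and Kurka [Ku] (centered). For $d\ge2$ the best results known to me are as follows; see also [CW].

* **Uncentered balls.** The bound was known only for special functions: block decreasing [AP2], radial [Lu] and characteristic [W1]. Weigt [W2] proved it for all functions when balls are replaced by cubes.
* **Centered operators on $\mathbb R^d$.** OpenAI [OAI] proved the bound for disks in the plane. Long [Lo] extended this to all dimensions and to convex bodies with Hölder continuous normal, as well as certain other $C^1$ bodies. He left general $C^1$ bodies and nonsmooth bodies, such as cubes, open.
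* **Fractional operators.** Weigt [W3] proved the endpoint bound on $\mathbb R^d$. Ramos, Saari and Weigt [RSW] treated order $\alpha=1$ on Lipschitz domains and asked which open sets admit the bound for $0<\alpha\le1$.

### New results

**Theorem 1.** *Let $\Omega\subset\mathbb R^d$ be any open set, possibly $\mathbb R^d$, and let $M$ be $\widetilde M_\Omega$ or $M_\Omega$. If $f\in L^1_{\rm loc}(\Omega)$ and $|Df|(\Omega)<\infty$, then $Mf\in L^1_{\rm loc}(\Omega)$ and*
$$|DMf|(\Omega)\le C_d\,|Df|(\Omega).$$
*If also $f\in W^{1,1}_{\rm loc}(\Omega)$, then $Mf\in W^{1,1}_{\rm loc}(\Omega)$, and so $\|\nabla Mf\|_{L^1(\Omega)}\le C_d\|\nabla f\|_{L^1(\Omega)}$.*

**Theorem 2.** *The same conclusions hold on $\mathbb R^d$ for $\widetilde M_K$ and $M_K$, with a constant depending only on $d$ and $\kappa$.*

For $\Omega\neq\mathbb R^d$ write $\delta(x)=\operatorname{dist}(x,\Omega^c)$ and $M^\Omega_\alpha f(x)=\sup_{r<\delta(x)}r^\alpha|f|_{B(x,r)}$.

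**Theorem 3.** *Let $\Omega\ne\mathbb R^d$ be open, $0<\alpha\le1$ and $q=d/(d-\alpha)$. For $f\in W^{1,1}(\Omega)$ we have $M_\alpha^\Omega f\in W^{1,q}_{\rm loc}(\Omega)$ and*
$$\|\nabla M^\Omega_\alpha f\|_q+\|\nabla f\|_1\sim_{d,\alpha}\|\delta^{\alpha-1}f\|_q+\|\nabla f\|_1 .$$

Thus $\|\nabla M^\Omega_\alpha f\|_q\lesssim\|f\|_{W^{1,1}(\Omega)}$ holds exactly when $\Omega$ supports the Hardy–Sobolev inequality $\|\delta^{\alpha-1}f\|_q\lesssim\|f\|_{W^{1,1}(\Omega)}$. This answers [RSW, Question 8.1], read with the scaling exponent $d/(d-\alpha)$.

Theorems 1 and 2 rest on a structure theorem. For $|w|=1$ and $0<\theta\le\frac12$ let
$$\mathcal C(w,\theta)=\{h:h\cdot w\ge\theta|h|\}.$$
Call $g$ *$(w,\theta)$-monotone* in a ball if $\partial_hg\ge0$ there, as a distribution, for all $h\in\mathcal C(w,\theta)$. Given $0<s<1$ and $\Lambda\ge1$, put
$$\|b\|_*=\|b\|_{L^1(\mathbb R^d)}+\sup_{h\ne0}|h|^{-s}\|b(\cdot+h)-b\|_{L^1(\mathbb R^d)},$$
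$$\beta(f)=\inf\{\|b\|_*: f-b\text{ is $(w,\theta)$-monotone in $B_\Lambda$ for some }w\}.$$
For a dyadic cube $Q$ with center $x_Q$ and side $\ell$, set $\beta_f(Q)=\ell^{d-1}\beta(f(x_Q+\ell\,\cdot))$.

**Theorem 4.** *For $f\in BV(\mathbb R^d)$, summing over all dyadic cubes of all sizes,*
$$\sum_Q\beta_f(Q)\le C_{d,s,\theta,\Lambda}\,|Df|(\mathbb R^d).$$

### Method and credit

On the line, the uncentered bound holds because every component of $\{Mf>\lambda\}$ meets $\{|f|>\lambda\}$ [Ta, AP1]. We recover this mechanism along lines in finitely many directions. At each location and scale it fails by at most $C\beta_f(Q)$, and Theorem 4 sums the failures.

The proof of Theorem 4 borrows De Giorgi's excess and Lipschitz approximation, and is in the spirit of quantitative differentiation [CKN]. In [OAI, Lo] the *gradient* is split into a cone-valued measure and summable errors. Here the function itself is split, and counting along lines replaces their direction histories.

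Section 4 is needed only for centered operators. It shares with [OAI] the use of an anchor in a thin shell and a sweep by nested bodies, and with [Lo] the concentration of normals. The localization in Section 5 is as in [OAI]. Section 6 uses a weight and a convexity observation from [RSW].

Apart from [W3], used only for Theorem 3, we need just the maximal theorem and standard BV theory [AFP]. We often use the following facts.

* Sobolev functions have equal gradients a.e. on the set where they agree.
* $|D\max(F,G)|\le|DF|+|DG|$ as measures.
* An absolutely continuous $\varphi$ on an interval satisfies the area formula $\int_X|\varphi'|=\int\#(X\cap\varphi^{-1}(\lambda))\,d\lambda$. For a.e. $\lambda$, $\varphi'$ exists and is nonzero on $\varphi^{-1}(\lambda)$.

## 2. Proof of Theorem 4

Constants in this section depend on $d,s,\theta,\Lambda$. Let $\chi_k$ be the normalized indicator of $B_{2^k}$ and let
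$$\phi_k=\chi_k*\chi_{k-1}*\chi_{k-2}*\cdots.$$
The $\phi_k$ are dilates of one smooth probability density, and $\phi_k$ is supported in $\overline B_{2^{k+1}}$. For a measurable set $E$ and a unit vector $w$ put
$$u=1_E,\qquad u_k=u*\phi_k,\qquad e_k=e_k^w=|\nabla u_k|-w\cdot\nabla u_k\ge0 .$$
Then $u_k=\chi_k*u_{k-1}$, and hence $e_k\le\chi_k*e_{k-1}$.

**Lemma 2.1.** *There is $\Lambda'=\Lambda'(d,\theta,\Lambda)$ such that for all $E,w$ there is an open set $H$ with $H+\mathcal C(w,\theta)\subset H$ and*
$$\|(1_E-1_H)1_{B_\Lambda}\|_*\lesssim\sum_{j\ge1}j^22^{-(1-s)j}a_j,\qquad a_j=\int_{B_{\Lambda'}}e_{-j}.$$

*Proof. Step 1: a pointwise inequality.* If $h\in\mathcal C(w,\theta/2)$ and $h\cdot p<0$, the angle between $p$ and $w$ is at least $\arcsin(\theta/2)$. So $-h\cdot p\lesssim|h|(|p|-w\cdot p)$ for every $p$, and
$$u_k(x)-u_k(x+h)\lesssim|h|\sup_{[x,x+h]}e_k\qquad(h\in\mathcal C(w,\theta/2)).\tag{2.1}$$

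Let $x\ne y$ be Lebesgue points of $u$ in $B_\Lambda$ with $y-x\in\mathcal C(w,\theta)$. Put $x_k=x+6\cdot2^kw$ and $y_k=y-6\cdot2^kw$. For $|z|\le2^k$ we have $x_k+z-x_{k-1}\in\mathcal C(w,\frac12)$. Averaging (2.1) over $z$ gives
$$u_{k-1}(x_{k-1})-u_k(x_k)\lesssim2^k\sup_{B(x,C2^k)}e_{k-1}.$$
The analogous bound at $y$ holds for $u_k(y_k)-u_{k-1}(y_{k-1})$.

Choose $k$ with $2^k\le c|y-x|<2^{k+1}$, where $c$ is so small that $k\le0$ and $y_k-x_k\in\mathcal C(w,\theta/2)$. Sum the two chains up to this $k$, and apply (2.1) between $x_k$ and $y_k$. Using $e_i\le\chi_i*e_{i-1}$ we obtain
$$u(x)-u(y)\le R(x)+R(y),\qquad R(x)=C\sum_{j\ge1}2^{j(d-1)}\int_{B(x,C2^{-j})}e_{-j}.\tag{2.2}$$

*Step 2: the set $H$.* Take $\Lambda'=\Lambda+C+1$. If $R(x)\ge\frac12$, then $\int_{B(x,C2^{-j})}e_{-j}\gtrsim j^{-2}2^{-j(d-1)}$ for some $j$. For each $j$, choose a maximal $2^{-j}$-separated set of such points in $B_\Lambda$. This covers them by
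$$n_j\lesssim j^22^{j(d-1)}a_j$$
balls of radius $2^{-j}$. Let $Z$ be the union of these balls over all $j$. Let $G$ be the set of density points of $E$ in $B_\Lambda\setminus Z$, and put $H=G+\operatorname{int}\mathcal C(w,\theta)$.

The set $H$ is empty or the epigraph of a $\theta^{-1}$-Lipschitz function, and $G\subset\overline H$. By (2.2), $u=1$ at every Lebesgue point in $H\cap B_\Lambda\setminus Z$. Hence $b=(u-1_H)1_{B_\Lambda}$ vanishes a.e. outside $Z$, and $\|b\|_1\lesssim\sum_jj^22^{-j}a_j$.

*Step 3: translates of $b$.* Fix $m\ge1$ and put $S_m=\sum_{j\le m}j^2a_j$. Let $Y$ be the part of $B_\Lambda$ covered by the chosen balls with $j\le m$. Both $Y$ and $Y\cap H$ have perimeter $\lesssim\sum_{j\le m}n_j2^{-j(d-1)}\lesssim S_m$. Since $0\le u_{-j}\le1$, for $|z|\le1$ and $j\ge1$ we have
$$\int_{Y+z}|\nabla u_{-j}|\le a_j+\int_{Y+z}\partial_wu_{-j}\lesssim a_j+S_m .$$
In particular $\|u_{1-j}-u_{-j}\|_{L^1(Y)}\lesssim2^{-j}(a_j+S_m)$. Therefore $\tilde b=(u_{-m}-1_H)1_Y$ satisfies
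$$|D\tilde b|(\mathbb R^d)\lesssim S_m,\qquad\|b-\tilde b\|_1\lesssim2^{-m}S_m+\sum_{j>m}j^22^{-j}a_j .$$
For $|h|\le2^{-m}$ it follows that
$$\|b(\cdot+h)-b\|_1\lesssim\sum_jj^2\min(2^{-j},2^{-m})a_j\le2^{-ms}\sum_jj^22^{-(1-s)j}a_j .$$
For $|h|>\frac12$ use the bound on $\|b\|_1$. ∎

For a dyadic cube $Q$ of side $2^k$ define the rescaled quantity
$$\mathfrak a_E(Q)=\min_{|w|=1}\sum_{j\ge1}j^22^{-(1-s)j}\int_{B(x_Q,\Lambda'2^k)}e^w_{k-j}.$$

**Lemma 2.2.** $\sum_Q\mathfrak a_E(Q)\lesssim\operatorname{Per}(E)$.

*Proof.* Fix $n$ with $2^{n-2}\ge\Lambda'+\sqrt d$. We have $u_{k+n}=\psi*u_{k-j}$ with $\psi=\chi_{k+n}*\dots*\chi_{k-j+1}$. The convolution of all factors but the first has second moment at most $4^{k+n}/3$. By Chebyshev's inequality it gives mass at least $11/27$ to $B(0,\frac342^{k+n})$. Thus $\psi\gtrsim2^{-kd}$ on $B(0,2^{k+n-2})$, uniformly in $j$.

For $x\in Q$ choose $w$ with $w\cdot\nabla u_{k+n}(x)=|\nabla u_{k+n}(x)|$. This choice does not depend on $j$, and
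$$2^{-kd}\int_{B(x_Q,\Lambda'2^k)}e^w_{k-j}\lesssim\psi*e^w_{k-j}(x)=\psi*|\nabla u_{k-j}|(x)-|\nabla u_{k+n}(x)|.$$
Put $P_k=\|\nabla u_k\|_1$. Summing in $j$ and integrating in $x$ gives
$$\sum_{\ell(Q)=2^k}\mathfrak a_E(Q)\lesssim\sum_{j\ge1}j^22^{-(1-s)j}(P_{k-j}-P_{k+n}).$$
The sequence $P_k$ is nonincreasing and lies in $[0,\operatorname{Per}(E)]$. Hence $\sum_k(P_{k-j}-P_{k+n})\le(j+n)\operatorname{Per}(E)$, and the sum over $j$ converges. ∎

*Proof of Theorem 4.* First let $f=\text{const}+\eta\sum_i1_{E_i}$, with $\eta>0$ and finitely many nested sets $E_i$. By the coarea formula, $|Df|(\mathbb R^d)=\eta\sum_i\operatorname{Per}(E_i)$. We use the two lemmas with $\theta_1=\theta/9$ and $\Lambda_1=2\Lambda/\theta_1$ in place of $\theta$ and $\Lambda$. It suffices to show
$$\beta_f(Q)\lesssim\eta\sum_i\mathfrak a_{E_i}(Q).\tag{2.3}$$
Rescale so that $x_Q=0$ and $\ell=1$. Lemma 2.1 gives $w_i$, $H_i$ and $b_i=(1_{E_i}-1_{H_i})1_{B_{\Lambda_1}}$ with $\|b_i\|_*\lesssim\mathfrak a_{E_i}(Q)$. We must find a common direction.

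If $\partial H_i$ misses $B_\Lambda$, then $1_{E_i}-b_i$ is constant there. If $\|b_i\|_1\ge|B_\Lambda|/2$, replace $b_i$ by $b_i+1_{H_i\cap B_\Lambda}$. This increases its norm by at most a constant factor and makes $1_{E_i}-b_i$ vanish on $B_\Lambda$.

Consider two remaining indices with $E_i\subset E_k$. Then $|(H_i\setminus H_k)\cap B_{\Lambda_1}|<|B_\Lambda|$. Pick $x_i\in\partial H_i\cap B_\Lambda$ and $x_k\in\partial H_k\cap B_\Lambda$. Suppose $|w_i-w_k|\ge8\theta_1$, and let $e$ be the unit vector along $w_i-w_k$. Then $e\cdot w_i=-e\cdot w_k\ge4\theta_1$. Every $y\in B(\Lambda e/\theta_1,\Lambda)$ therefore satisfies
$$y-x_i\in\operatorname{int}\mathcal C(w_i,\theta_1),\qquad x_k-y\in\mathcal C(w_k,\theta_1).$$
So this ball lies in $H_i\setminus H_k$, a contradiction.

The remaining $w_i$ are thus within $8\theta_1$ of one unit vector $w$, and $\mathcal C(w,\theta)\subset\mathcal C(w_i,\theta_1)$ for them. Hence $f-\eta\sum_ib_i$ is $(w,\theta)$-monotone in $B_\Lambda$, which proves (2.3).

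By the coarea formula, any $f\in BV$ is an $L^1$ limit of such functions $f_n$ with $\limsup|Df_n|(\mathbb R^d)\le|Df|(\mathbb R^d)$. Since $\|b\|_*\lesssim\|b\|_1+\|b\|_1^{1-s}|Db|(\mathbb R^d)^s$, we have $\beta_{f_n}(Q)\to\beta_f(Q)$ for each $Q$. Fatou's lemma finishes the proof. ∎

## 3. One scale

In Sections 3–5 constants depend only on $d$ and $\kappa$. Let $A_f(z,r)=f_{z+rK}$, with no absolute value. Let $K^0=K$ in the uncentered case and $K^0=\{0\}$ in the centered case. Define
$$\mathcal S_kf(x)=\max\{A_f(x-ra,r):2^{k-1}\le r\le2^k,\ a\in K^0\}.$$
Then $\|\mathcal S_0f-\mathcal S_0g\|_\infty\lesssim\|f-g\|_1$. Fix
$$c_0=\frac{\kappa}{32\sqrt d},\qquad T=\frac{100\sqrt d}{c_0},\qquad\theta=\frac{\kappa}{100T},\qquad\Lambda=10T,\qquad s=\frac{19}{20},$$
and a finite $c_0$-net $V$ of the unit sphere. Let $Q_0=[-\frac12,\frac12]^d$.

Say that a Lipschitz function $F$ *rises from $x$ along $v$ for time $t>0$* if $F$ is differentiable at $x$ and
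$$\partial_vF(x)\ge c_0|\nabla F(x)|>0,\qquad F\ge F(x)\ \text{ on }[x,x+tv].$$
In that case
$$\text{no }x'\in(x,x+tv]\text{ has both }F(x')=F(x)\text{ and }\partial_vF(x')>0,\tag{3.1}$$
because $F<F(x')$ just before such a point. Given $f$, call $x$ *linked for $F$* if $F$ rises from $x$ along some $v\in V$ for a time $t$ with $f(x+tv)>F(x)$.

**Proposition 3.1.** *For $f\in C_c^\infty$ and $F=\mathcal S_0f$,*
$$\int_{\{x\in Q_0\text{ not linked for }F\}}|\nabla F|\lesssim\beta(f).$$

The proof uses one lemma for each type of operator.

**Lemma 3.2.** *Let $F\in W^{1,1}_{\rm loc}(U)$ and let $X\subset U\cap\overline B(z,R)$ be measurable. Suppose that for each $x\in X$ the convex hull of $\{x\}\cup B(z,\sigma)$ lies in $U$, and that $F\ge F(x)$ on it. Then for Borel $I\subset\mathbb R$,*
$$\int_{X\cap\{F\in I\}}|\nabla F|\le C_dR^d\sigma^{-1}|I|.$$

*Proof.* By approximate differentiability, a.e. $x\in X$ satisfies $\nabla F(x)\cdot(y-x)\ge0$ for all $y\in B(z,\sigma)$. That is,
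$$\nabla F(x)\cdot(z-x)\ge\sigma|\nabla F(x)|.\tag{3.2}$$
On a.e. ray from $z$, $F$ has a locally absolutely continuous representative. As in (3.1), it is injective on $X\cap\{\nabla F\ne0\}$ along that ray, up to a null set. Apply the area formula on rays and use polar coordinates. ∎

**Lemma 3.3.** *In the centered case, let $f=g+b\in C_c^\infty$, where $g$ is $(w,\theta)$-monotone in $B_\Lambda$. For every unit vector $u$ with $u\cdot w\ge\frac12$,*
$$\int_{B_{2T}}(\partial_u\mathcal S_0f)_-\lesssim\|b\|_* .$$

Lemma 3.3 is proved in Section 4.

*Proof of Proposition 3.1.* Let $f=g+b$, where $g$ is $(w,\theta)$-monotone in $B_\Lambda$. Put $G=\mathcal S_0g$. Then $|F-G|\le\eta:=C\|b\|_1$, and $G$ is $(w,\theta)$-monotone in $B_{\Lambda-2}$.

Call $x\in Q_0$ *good* if $F$ rises from $x$ for time $T$ along some $v\in V$ with $v\cdot w\ge c_0$.

*Good points that are not linked.* Fix such a $v$ and a line $a+\mathbb Rv$ meeting $Q_0$, with $a\perp v$. Let $J=a+[\frac T2,\frac T2+1]v$. For $x\in Q_0$, the sets averaged in $G(x)$ lie in $B_{2\sqrt d}$. Also $J-B_{2\sqrt d}\subset\mathcal C(w,\theta)$. So for a.e. $a$ we have $g\ge\max_{Q_0}G$ a.e. on $J$, and therefore
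$$\max_Jf\ge\max_{Q_0}F-\eta-\int_J|b|.$$
Consider the points $x\in Q_0$ on this line that are good in direction $v$ and not linked. For them $J\subset(x,x+Tv]$, so $F(x)\ge\max_Jf$. Their values thus lie in an interval of length $\eta+\int_J|b|$, and they are distinct by (3.1). Apply the area formula, integrate in $a$, and sum in $v$. The good points that are not linked contribute $\lesssim\|b\|_1$.

It remains to bound $\int|\nabla F|$ over the points of $Q_0$ that are not good.

*Uncentered case.* Let $\sigma=\kappa/4$. For $x\in Q_0$ let $S\ni x$ be a maximizing body. It has diameter at most $2$, and $F\ge F(x)$ on $S$. It contains $\overline B(z,\sigma)$ for some $z$ in a fixed finite $\sigma$-net of $B_{2\sqrt d}$.

Cover $B_{2T}$ by boundedly many closed cubes $P$ of diameter $\sigma/4$, each meeting $B_{2T}$, and put
$$I=\bigcup_P\,[\min_PF,\ \min_PF+2\eta].$$
Lemma 3.2 gives $\int_{Q_0\cap\{F\in I\}}|\nabla F|\lesssim\eta$. We show that $x$ is good whenever $\nabla F(x)\neq0$ and $\lambda=F(x)\notin I$.

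First,
$$y\in B_{2T},\quad(y-z)\cdot w\ge-\sigma/2\quad\Longrightarrow\quad F(y)>\lambda.\tag{3.3}$$
Indeed, let $y\in P$ and $y_0=z-\sigma w\in S$. Every $y'\in P$ has $(y'-y_0)\cdot w\ge\sigma/4\ge\theta|y'-y_0|$, so $G(y')\ge G(y_0)$. Thus $\min_PF\ge F(y_0)-2\eta\ge\lambda-2\eta$. Since $\lambda\notin I$, this forces $\min_PF>\lambda$.

The conclusion of (3.3) fails for $y=x$, so $(z-x)\cdot w>\sigma/2$. Choose $v\in V$ within $c_0\le\sigma/8$ of $(z-x)/|z-x|$. Then $v\cdot w\ge c_0$, and (3.2) gives $\partial_vF(x)\ge c_0|\nabla F(x)|$. The point $z'=x+|z-x|v$ is within $\sigma/4$ of $z$, so $[x,z']\subset S$. On $[z',x+Tv]$, (3.3) applies. Hence $x$ is good.

*Centered case.* Fix $v\in V$ with $|v-w|\le c_0$. If $\partial_vF(x)<c_0|\nabla F(x)|$, then $\partial_hF(x)\le-c_0|\nabla F(x)|$ for one of the vectors $h=v\pm\frac14\mathbf e_i$, where $\mathbf e_i$ is the standard basis. These vectors lie in $\mathcal C(w,\frac12)$, so such points contribute $\lesssim\|b\|_*$ by Lemma 3.3.

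At any other point that is not good and has $\nabla F(x)\ne0$, we have $\partial_vF(x)>0$, and $F$ returns to the value $F(x)$ on $(x,x+Tv]$. Send $x$ to its first return. This map is injective on each level set of each line. For a.e. level it lands where $\partial_vF<0$. By the area formula these points contribute at most $c_0^{-1}\int_{B_{2T}}(\partial_vF)_-\lesssim\|b\|_*$. ∎

## 4. The centered estimate: proof of Lemma 3.3

By homogeneity assume $\|b\|_*\le1$. The left side of the estimate is lower semicontinuous under uniform convergence of $\mathcal S_0f$. After mollifying, we may therefore assume that $g$ and $b$ are smooth with bounded derivatives, and that $g$ is monotone in $B_{\Lambda-1}$. There $\nabla g$ lies in the convex cone $\Gamma$ dual to $\mathcal C(w,\theta)$, and
$$\big|p-|p|w\big|\le2\theta|p|,\qquad u\cdot p\ge|p|/4\qquad(p\in\Gamma).\tag{4.1}$$

### 4.1. Two tools

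Let $N$ be the gauge of $K$ and let $\xi=\nabla N$, which exists a.e. It is homogeneous of degree $0$ and satisfies
$$\xi(a)\cdot a=N(a),\qquad\xi(a)\cdot a'\le N(a'),\qquad1\le|\xi|\le1/\kappa.$$

Fix $x$ and write $K_r=x+rK$. For smooth $h$ put
$$p_h(r)=r\nabla_xA_h(x,r)=\frac r{|K_r|}\int_{K_r}\nabla h,\qquad q_h(r)=r\partial_rA_h(x,r)=\frac1{|K_r|}\int_{K_r}(y-x)\cdot\nabla h\,dy.$$
Let $m$ be the probability measure on $\partial K$ given by polar coordinates with respect to $K$. For $|\xi_0|\le1/\kappa$, the divergence theorem gives
$$\mathcal E_h(r):=p_h(r)-q_h(r)\xi_0=d\int_{\partial K}h(x+rz)(\xi(z)-\xi_0)\,dm(z)+d\,A_h(x,r)\,\xi_0 .$$
Hence $\int_{1/4}^2|\mathcal E_h|\,dr\lesssim\|h\|_1$. Differentiating in $r$ gives, for $\frac14\le r_1\le r_2\le2$,
$$|\mathcal E_h(r_2)-\mathcal E_h(r_1)|\lesssim\int_{K_{r_2}\setminus K_{r_1}}|\xi(y-x)-\xi_0||\nabla h|\,dy+(r_2-r_1)\int_{K_{r_2}}|\nabla h|.\tag{4.2}$$

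The next lemma makes the first integral small for most $x$. It needs no bound on total mass and no smoothness of $K$.

**Lemma 4.1.** *Let $\mu\ge0$ be a measure with continuous density, let $L>0$ and let $0<\rho<\frac1{10}$. When $\frac12\le N(y-x)\le1$, put*
$$\Sigma=\{y':|N(y'-x)-N(y-x)|\le2\rho,\ \ \mu(x+N(y'-x)K)\le L\},$$
$$W_\mu(x,y)=\int_\Sigma|\xi(y'-x)-\xi(y-x)|\,d\mu(y').$$
*Otherwise put $W_\mu(x,y)=0$. Then $\int W_\mu(x,y)\,dx\lesssim L\sqrt\rho$ for every $y$.*

*Proof.* Write $a=y-x$, $\zeta=\xi(y'-x)$ and $\epsilon=\sqrt\rho$. For $e=\pm\mathbf e_i$, add the inequalities $\zeta\cdot(a+\epsilon e)\le N(a+\epsilon e)$ and $\xi(a)\cdot(a-\epsilon e)\le N(a-\epsilon e)$. This gives
$$\epsilon|\zeta-\xi(a)|\lesssim\sum_i\big[N(a+\epsilon\mathbf e_i)+N(a-\epsilon\mathbf e_i)-2N(a)\big]+\big(N(a)-\zeta\cdot a\big).$$
The second differences are nonnegative. Testing against a smooth cutoff shows that their integrals over $|a|\le1$ are $O(\epsilon^2)$. Since $\mu(\Sigma)\le L$, they contribute $O(L\epsilon)$ to $\int W_\mu\,dx$.

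For the last term write $a=tz$ with $z\in\partial K$, so that $N(a)-\zeta\cdot a=t(1-\zeta\cdot z)$. Let $S=y-tz+(t+\varsigma)K$ and $\Phi(t,\varsigma)=\mu(S)$. If $\omega$ is the density of $\mu$, then
$$\partial_t\Phi=\int_{\partial S}\frac{1-\zeta\cdot z}{|\zeta|}\,\omega\,d\mathcal H^{d-1}\ge0 .$$
By the coarea formula,
$$\int_{1/2}^1\int_\Sigma(1-\zeta\cdot z)\,d\mu\,dt=\int_{-2\rho}^{2\rho}\int_{1/2}^1\partial_t\Phi\,1_{\{\Phi\le L\}}\,dt\,d\varsigma\le4\rho L .$$
After integration in $z$, this term contributes $O(L\rho/\epsilon)$. ∎

### 4.2. Exceptional sets

Let $b_j=b*\phi_{-20j}$ and $h_j=g+b_j$. Let $j_0$ be a large constant. For a given $j>j_0$ abbreviate
$$\tau=2^{-j},\qquad\rho=\tau^{14},\qquad L=\tau^{-2},\qquad\Delta=b_j-b_{j-1},$$
and define the measures
$$d\nu=(|\nabla b_j|+|\nabla b_{j-1}|)\,dy',\qquad d\mu=|\nabla g|\,dy'+d\nu,$$
$$d\mu^\pm_y=\big(\pm w\cdot(y-y')-\tfrac\kappa8\big)_+|\nabla g(y')|\,dy'.$$
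Since $s=19/20$, we have $\nu(\mathbb R^d)\lesssim\tau^{-1}$ and $\|\Delta\|_1\lesssim\tau^{19}$.

Let $X_j$ be the set of $x$ for which at least one of the following holds:
$$\nu\{y:\operatorname{dist}(N(y-x),\{\tfrac12,1\})\le2\rho\}\ge\tau,\qquad\int(W_\mu+W_{\mu_y^+}+W_{\mu_y^-})(x,y)\,d\nu(y)\ge\tau^2 .$$
Fubini's theorem, Chebyshev's inequality and Lemma 4.1 give
$$|X_j|\lesssim\rho\tau^{-2}+L\sqrt\rho\,\tau^{-3}\lesssim4^{-j}.\tag{4.3}$$

### 4.3. A chain of radii

Fix $x\in B_{2T}$ at which $F=\mathcal S_0f$ is differentiable, and a maximizing radius $r_*$. Then $p_f(r_*)=r_*\nabla F(x)$.

We use Ekeland's penalization to choose $r_j\in[\frac12,1]$ with
$$A_{h_j}(x,t)\le A_{h_j}(x,r_j)+C_02^{-j}|t-r_j|\qquad(\tfrac12\le t\le1).\tag{4.4}$$
The constant $C_0\ge1$ is fixed below, before $j_0$. For all large $n$ we may start with $r_n=r_*$, since $\|\nabla(f-h_n)\|_\infty=o(2^{-n})$. Given $r_j$, let $r_{j-1}$ maximize
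$$t\mapsto A_{h_{j-1}}(x,t)-C_02^{1-j}|t-r_j|$$
on $[\frac12,1]$. The triangle inequality gives (4.4) for $j-1$.

Write $r=r_j$ and $r'=r_{j-1}$. Comparing the choice of $r'$ with (4.4) gives
$$C_0\tau|r'-r|\le A_\Delta(x,r)-A_\Delta(x,r').\tag{4.5}$$
The right side is $O(\tau^{19})$, so $|r'-r|<\rho$.

**Claim.** *If $j>j_0$, $x\notin X_j$ and $u\cdot p_{h_j}(r)<0$, then $|p_{h_j}(r)-p_{h_{j-1}}(r')|\lesssim\tau$.*

*Proof.* Use (4.2) to compare $\mathcal E_\Delta(t)$ with its mean over $[r-\rho,r]$, which is $O(\tau^{19}/\rho)$. For $|t-r|\le\rho$ we get
$$|\mathcal E_\Delta(t)|\lesssim\tau+\int_{K_{\max(r,t)}\setminus K_{r-\rho}}|\xi(y'-x)-\xi_0|\,d\nu(y').\tag{4.6}$$

*Case 1: $\nu(K_{r+\rho}\setminus K_{r-\rho})<\tau$.* Taking $\xi_0=0$ and $\xi_0=\mathbf e_1$ in (4.6) gives $|p_\Delta|+|q_\Delta|\le C_1\tau$ on $[r-\rho,r+\rho]$, with $C_1$ independent of $C_0$. Fix $C_0=2C_1+1$. Then (4.5) forces $r'=r$, and the claim follows.

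*Case 2: $\nu(K_{r+\rho}\setminus K_{r-\rho})\ge\tau$.* Since $x\notin X_j$, we have $[r-\rho,r+\rho]\subset(\frac12,1)$. So (4.4) gives
$$|q_{h_j}(r)|+|q_{h_{j-1}}(r')|\lesssim\tau.\tag{4.7}$$
Again since $x\notin X_j$, there is $y\in K_{r+\rho}\setminus K_{r-\rho}$ at which $\xi_0:=\xi(y-x)$ exists and all three quantities $W$ are at most $\tau$. Thus for $\lambda\in\{\mu,\mu_y^+,\mu_y^-\}$ and $r\le R\le r+\rho$,
$$\lambda(K_R)\le L\quad\Longrightarrow\quad\int_{K_R\setminus K_{r-\rho}}|\xi(y'-x)-\xi_0|\,d\lambda(y')\le\tau.\tag{4.8}$$

The hypothesis $u\cdot p_{h_j}(r)<0$ and (4.1) give $\mu(K_r)\lesssim\tau^{-1}$. In particular $\mu(K_r)<L$. If also $\mu(K_{r'})\le L$, then (4.2) and (4.6)–(4.8) give
$$p_{h_j}(r)-p_{h_{j-1}}(r')=\mathcal E_\Delta(r)+\mathcal E_{h_{j-1}}(r)-\mathcal E_{h_{j-1}}(r')+O(\tau)=O(\tau),$$
as claimed.

It remains to exclude $\mu(K_{r'})>L$. In that event $\mu(K_R)=L$ for some $R\in(r,r')$. By (4.2) and (4.8),
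$$|p_g(R)-q_g(R)\xi_0|\le|\mathcal E_g(r)|+O(\tau)\lesssim\tau^{-1}.$$
On the other hand, $p_g(R)\in\Gamma$ and $|p_g(R)|\gtrsim\int_{K_R}|\nabla g|\gtrsim\tau^{-2}$. For $j_0$ large there is therefore a sign, fixed from now on, such that
$$\pm q_g(R)\gtrsim\tau^{-2},\qquad\Big|\frac{\xi_0}{|\xi_0|}\mp w\Big|\le3\theta .$$
Put $\lambda=\mu_y^\pm$.

If $y'\in K_{r'}\setminus K_r$ lies in the support of $\lambda$, then $\xi_0\cdot(y-y')\ge\kappa/8-6\theta\ge\kappa/16$. Hence
$$(\xi(y'-x)-\xi_0)\cdot(y'-x)=N(y'-x)-N(y-x)+\xi_0\cdot(y-y')\ge\kappa/32 .$$
By (4.8), $\lambda(K_t\setminus K_r)\lesssim\tau$ for $t\in[r,r']$, as long as $\lambda(K_t)\le L$. Since $\lambda(K_r)\lesssim\tau^{-1}$, continuity shows that the value $L$ is never reached. Thus $\lambda(K_{r'}\setminus K_r)\lesssim\tau$.

Moreover $\pm w\cdot(y-x)\ge\kappa/2-3\theta\ge\kappa/4$. By (4.1), for $y'\in K_{r'}$,
$$\pm(y'-x)\cdot\nabla g(y')\ge|\nabla g(y')|\big(\tfrac\kappa4-2\theta\mp w\cdot(y-y')\big)\ge-\frac{d\lambda}{dy'}.$$
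Integrating over $K_{r'}\setminus K_R$ gives
$$\pm|K_{r'}|\,q_g(r')\ge\pm|K_R|\,q_g(R)-O(\tau)\gtrsim\tau^{-2}.$$
But $|q_g(r')|\le|q_{h_{j-1}}(r')|+|q_{b_{j-1}}(r')|\lesssim\tau^{-1}$. This is a contradiction when $j_0$ is large. ∎

To finish, let $J(x)$ be the largest $j>j_0$ with $x\in X_j$, or $j_0$ if there is none. By (4.3), $J$ is finite a.e. and $\int_{B_{2T}}2^{J}\lesssim1$. For $j>J$ the claim gives
$$(u\cdot p_{h_j}(r_j))_-\le(u\cdot p_{h_{j-1}}(r_{j-1}))_-+C2^{-j}.$$
By (4.1), $(u\cdot p_{h_J}(r_J))_-\lesssim\|\nabla b_J\|_1\lesssim2^J$. Sum over $J<j\le n$ and let $n\to\infty$. We obtain $(\partial_uF(x))_-\lesssim2^{J(x)}$, which proves Lemma 3.3. ∎

## 5. Summing the scales: proof of Theorem 2

Let $f\in C_c^\infty$ and $F=\max(f,\mathcal S_{k_0}f,\dots,\mathcal S_{k_1}f)$. We show
$$\|\nabla F\|_1\lesssim\|\nabla f\|_1,\tag{5.1}$$
uniformly in $k_0$ and $k_1$.

The set $\{F=f\}$ contributes at most $\|\nabla f\|_1$. At a.e. other $x$ there is $k$ with $F(x)=\mathcal S_kf(x)$ and $\nabla F(x)=\nabla\mathcal S_kf(x)$.

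Apply Proposition 3.1, rescaled, on each dyadic cube of side $2^k$. By Theorem 4, the points that are not linked for their $\mathcal S_kf$ contribute
$$\lesssim\sum_Q\beta_f(Q)\lesssim\|\nabla f\|_1.$$

The remaining points are linked for $F$, since $F\ge\mathcal S_kf$. Fix $v\in V$, a line parallel to $v$, and a level $\lambda$. Consider the points $x$ of this line with $F(x)=\lambda$ that are linked in direction $v$. Their segments $[x,x+tv]$ are disjoint by (3.1). Each segment contains a point where $f=\lambda$, since $f(x)\le\lambda<f(x+tv)$. By the area formula, the linked points contribute at most $c_0^{-1}\sum_{v\in V}\|\partial_vf\|_1$. This proves (5.1).

Now put
$$\mathcal M_Rf(x)=\sup\{A_f(x-ra,r):0<r\le R,\ a\in K^0\}.$$
Each $\mathcal S_k$ is continuous from $L^1$ to $L^\infty$. So (5.1) extends to $f\in BV(\mathbb R^d)$, as a variation bound, by smooth approximation and lower semicontinuity. We have $\mathcal M_Rf\ge f$ a.e., and $\mathcal M_Rf\in L^{d/(d-1)}$ by the Sobolev and maximal inequalities. Letting $k_0\to-\infty$ and rescaling gives
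$$|D\mathcal M_Rf|(\mathbb R^d)\lesssim|Df|(\mathbb R^d).$$
Apply this to $\chi\cdot(f-f_{B(x_0,4R)})$, where the cutoff $\chi$ equals $1$ on $B(x_0,3R)$ and is supported in $B(x_0,4R)$. Poincaré's inequality gives, for $f\in BV(B(x_0,4R))$,
$$|D\mathcal M_Rf|(B(x_0,R))\lesssim|Df|(B(x_0,4R)).\tag{5.2}$$

Next let $f\in W^{1,1}(\mathbb R^d)$ and let $Z$ be a compact null set. For $\epsilon<R$, $\mathcal M_Rf$ is the maximum of $\mathcal M_\epsilon f$ and a Lipschitz function. Covering $Z$ by $\epsilon$-balls and using (5.2),
$$|D\mathcal M_Rf|(Z)\le|D\mathcal M_\epsilon f|(Z)\lesssim\int_{Z+B_{4\epsilon}}|\nabla f|\longrightarrow0\qquad(\epsilon\to0).$$
So $D\mathcal M_Rf$ is absolutely continuous. By the same cutoff, $\mathcal M_Rf\in W^{1,1}(B(x_0,R))$ whenever $f\in W^{1,1}(B(x_0,4R))$.

Finally let $f$ be as in Theorem 2. Since $|D|f||\le|Df|$, we may assume $f\ge0$. Up to an additive constant $f\in L^{d/(d-1)}$, so $Mf\in L^1_{\rm loc}$. As $R\to\infty$ we have $\mathcal M_Rf\uparrow Mf$, and (5.2) gives the variation bound. The Sobolev assertion follows because $Mf$ is the maximum of $\mathcal M_1f$ and a Lipschitz function.

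This proves Theorem 2, and hence Theorem 1 for $\Omega=\mathbb R^d$. ∎

## 6. Domains: proof of Theorem 1

Let $K=\overline B_1$ and $\Omega\neq\mathbb R^d$. Suppose first that $0\le f\in W^{1,1}_{\rm loc}(\Omega)$ and $\nabla f\in L^1(\Omega)$. The function $A(z,r)=f_{B(z,r)}$ and its first derivatives extend continuously to $\{0<r\le\delta(z)\}$, and
$$|\nabla_{z,r}A|\lesssim r^{-d}\int_{B(z,r)}|\nabla f|.\tag{6.1}$$
Integrate this in the radius and use $r-|y-z|\le\delta(y)$. For $B(z,r)\subset\Omega$ we get
$$|f_{B(z,r)}-f_{B(z,r/2)}|\lesssim r^{-d}\int_{B(z,r)}\delta\,|\nabla f|.\tag{6.2}$$
Fix a Whitney cover of $\Omega$ by balls $U_i=B(x_i,\epsilon_i)$, with $\epsilon_i=\delta(x_i)/10$, such that the dilates $4U_i$ have bounded overlap.

### 6.1. Weak differentiability

We first describe how to move an admissible ball. Let $B=B(z,r)\subset\Omega$ and $x'=z+(r+t)e\in\Omega$, with $|e|=1$ and $0<t\le\delta(x')/2$. For $0<\varsigma\le t$ put
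$$x_\varsigma=z+(r+\varsigma)e,\qquad\frac1{r_\varsigma}=\frac1r+\frac{8\varsigma}{\delta(x')^2},\qquad B^\varsigma=B(x_\varsigma-r_\varsigma e,r_\varsigma).$$
If $x_\varsigma+y\in B^\varsigma\setminus B$, then
$$|y|^2/r_\varsigma<-2y\cdot e\le|y|^2/r+2\varsigma,$$
so $|y|<\delta(x')/2$. Thus $B^\varsigma\subset\Omega$, and $x'\in\partial B^t$. Letting $\varsigma\to0$ shows in particular that $\widetilde M_\Omega f(x)$ is unchanged if we allow $x\in\overline B$. We allow this from now on.

Fix $i$. For $x\in U_i$ let $\Psi_0(x)$ be the supremum defining $Mf(x)$, restricted to radii at least $\epsilon_i$. It is bounded on $U_i$: contract any such ball towards $x$, and use (6.1) and $d\ge2$. There is also $L_i<\infty$ with
$$Mf(x')\ge\Psi_0(x)-L_i|x-x'|\qquad(x,x'\in U_i).$$
In the centered case, move the center while keeping $r/\delta$ fixed, and use (6.1). In the uncentered case, if $x'\notin\overline B$, use the balls $B^\varsigma$. Their radii are bounded below, and their averages change at rate
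$$\lesssim(1+r_\varsigma^2\epsilon_i^{-2})\,r_\varsigma^{-d}\,\|\nabla f\|_1,$$
which is bounded since $d\ge2$.

The function $\Psi(x')=\sup_{x\in U_i}(\Psi_0(x)-L_i|x-x'|)$ is Lipschitz and satisfies $\Psi_0\le\Psi\le Mf$. Hence $Mf=\max(\mathcal M_{\epsilon_i}f,\Psi)$ on $U_i$, and $Mf\in W^{1,1}_{\rm loc}(\Omega)$ by Section 5.

For the norm bound we may assume that $\Omega$ is bounded, since the maximal functions relative to $\Omega\cap B_n$ increase to $Mf$. Then the supremum $\Psi_0$ is attained. By (5.2), the sets $U_i\cap\{Mf=\mathcal M_{\epsilon_i}f\}$ together contribute $\lesssim\|\nabla f\|_1$. It remains to integrate $|\nabla Mf|$ over
$$Y=\{x\in\Omega:Mf(x)\text{ is attained by a ball of radius }r\ge\delta(x)/11\}.$$

### 6.2. Large uncentered balls

Let $B=B(z,r)$ be such a ball for $x$. Then $\delta\le13r$ on $B$. Assign to $x$ a dyadic cube $Q\ni z$ with $r/4<\operatorname{diam}Q\le r/2$, and let $\ell$ be its side. By (6.2) and Poincaré's inequality on $B(z,r/2)$,
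$$|Mf(x)-f_Q|\lesssim\ell^{-d}\int_{\Omega_Q}\delta|\nabla f|,\qquad\Omega_Q=\{y\in\Omega:|y-x_Q|+\delta(y)\le C\ell\}.$$
Also $Mf\ge Mf(x)$ on $B\supset B(x_Q,\ell/2)$. Apply Lemma 3.2 to the points assigned to $Q$, and sum over $Q$:
$$\int_Y|\nabla Mf|\lesssim\int_\Omega|\nabla f(y)|\sum_{Q:\,y\in\Omega_Q}\frac{\delta(y)}{\ell(Q)}\,dy\lesssim\|\nabla f\|_1 .$$
The inner sum is bounded because it has boundedly many terms at each scale, and only scales $\ell\gtrsim\delta(y)$ occur.

### 6.3. Large centered balls

For a.e. $x$ there is a unique nearest point $\pi(x)\in\Omega^c$, and $n=\nabla\delta(x)=(x-\pi(x))/\delta(x)$. As in [RSW], consider the weight
$$\Theta(x,y)=\frac{|y-\pi(x)|}{\delta(x)}\,1_{\{|y-x|<\delta(x)\}}\le2 .$$

Let $x\in Y$ have maximizing radius $r\ge\delta(x)/11$. Near $x$ we have $Mf(x')\ge A(x',r+\delta(x')-\delta(x))$, with equality at $x$. So for a.e. such $x$ and every unit vector $e$, writing $\zeta=(y-x)/r$,
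$$\partial_eMf(x)=\frac1{|B_r|}\int_{B(x,r)}\nabla f(y)\cdot\big(e+(e\cdot n)\zeta\big)\,dy .$$
The rotation field $(n\cdot\zeta)e-(e\cdot\zeta)n$ is divergence free and tangent to the sphere, so adding it does not change the integral. The resulting affine field vanishes at $y=x-rn$. That point is the projection of $\pi(x)$ onto $\overline B(x,r)$, so $|y-(x-rn)|\le|y-\pi(x)|$ on the ball. Therefore
$$|\nabla Mf(x)|\lesssim\delta(x)^{-d}\int_\Omega\Theta(x,y)|\nabla f(y)|\,dy.\tag{6.3}$$
It now suffices to prove
$$\int_\Omega\Theta(x,y)\,\delta(x)^{-d}\,dx\lesssim1\qquad(y\in\Omega).\tag{6.4}$$

The function $h(x)=\delta(x)^2-|x-y|^2$ is an infimum of affine functions, hence concave. Its gradient is $2(y-\pi(x))$ a.e. On the set $\{h>0,\ R\le\delta<2R\}$ we have $|x-y|<2R$ and $h\le4R\delta(y)$. This set is empty unless $\delta(y)\le4R$.

The superlevel sets of $h$ are convex, so their perimeter in $B(y,2R)$ is $O(R^{d-1})$. By the coarea formula, $|\nabla h|$ has integral $\lesssim R^d\delta(y)$ over the set above. That set therefore contributes $\lesssim\delta(y)/R$ to (6.4). Summing over dyadic $R\ge\delta(y)/4$ proves (6.4).

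### 6.4. BV functions

For general $f$, take $f_n\in C^\infty(\Omega)$ with $\|f_n-f\|_{L^1(\Omega)}\to0$ and $\|\nabla f_n\|_1\to|Df|(\Omega)$. The weak $(1,1)$ inequality gives $Mf_n\to Mf$ in measure. The gradients of $Mf_n$ are bounded in $L^1$, so the Sobolev–Poincaré inequality upgrades this to convergence in $L^1_{\rm loc}$. Lower semicontinuity completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

We use Weigt's theorem [W3, Theorem 1.1]: for $h\in W^{1,1}(\mathbb R^d)$, the global centered fractional maximal function $M_\alpha h$ is weakly differentiable and $\|\nabla M_\alpha h\|_q\lesssim_{d,\alpha}\|\nabla h\|_1$.

Assume $f\ge0$ and write $F=M^\Omega_\alpha f$. With the Whitney balls of Section 6, put
$$m_i=f_{U_i},\qquad o_i=\epsilon_i^{-1}\int_{\Omega\cap12U_i}\delta|\nabla f|,\qquad\mathcal N=\Big(\sum_i(\epsilon_i^{d-1}m_i)^q\Big)^{1/q}.$$
As in §6.2, $\sum_io_i\lesssim\|\nabla f\|_1$. The Sobolev–Poincaré inequality and (6.2) give
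$$\|f-m_i\|_{L^q(4U_i)}\lesssim\epsilon_i^{1-\alpha}o_i,\qquad|f_{B(x,r)}-m_i|\lesssim\epsilon_i^{1-d}o_i\tag{7.1}$$
for $x\in U_i$ and $\delta(x)/11\le r\le\delta(x)$. Since $\|\delta^{\alpha-1}\|_{L^q(U_i)}\sim\epsilon_i^{d-1}$, the first estimate yields
$$\|\delta^{\alpha-1}f\|_q+\|\nabla f\|_1\sim\mathcal N+\|\nabla f\|_1.$$
It remains to compare $\mathcal N$ with $\|\nabla F\|_q$.

*Upper bound.* Let $f_i$ be $f$ times a cutoff that takes values in $[0,1]$, equals $1$ on $2U_i$ and is supported in $4U_i$. For $x\in U_i$ the ball $B(x,\delta(x))$ contains $4U_i$, so $M_\alpha f_i\le F$ on $U_i$. Hence, on $U_i$,
$$F=\max(M_\alpha f_i,\Psi),\qquad\Psi(x)=\max_{1/11\le t\le1}(t\delta(x))^\alpha A(x,t\delta(x)).$$
The function $\Psi$ is locally Lipschitz, so $F\in W^{1,q}_{\rm loc}$. By Weigt's theorem and (7.1),
$$\|\nabla M_\alpha f_i\|_q\lesssim\epsilon_i^{d-1}m_i+o_i.$$
At a.e. point of $U_i$ where $F=\Psi$, the argument for (6.3), the product rule and (7.1) give
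$$|\nabla F(x)|\lesssim\epsilon_i^{\alpha-1}(m_i+\epsilon_i^{1-d}o_i)+\delta(x)^{\alpha-d}\int_\Omega\Theta(x,y)|\nabla f(y)|\,dy .$$
The first term has $L^q(U_i)$ norm $\lesssim\epsilon_i^{d-1}m_i+o_i$. The second has $L^q(\Omega)$ norm $\lesssim\|\nabla f\|_1$, by Minkowski's inequality, $\Theta^q\lesssim\Theta$ and (6.4). Thus $\|\nabla F\|_q\lesssim\mathcal N+\|\nabla f\|_1$.

*Lower bound.* On $U_i$,
$$|F(x)-m_i\delta(x)^\alpha|\le\sup_{r<\delta(x)}r^\alpha|f_{B(x,r)}-m_i|.$$
The right side has $L^q(U_i)$ norm $\lesssim\epsilon_io_i$, by (7.1) and, for $r<\delta(x)/11$, the maximal theorem.

The function $\delta$ is $1$-Lipschitz and decreases at unit speed from $x_i$ towards a nearest boundary point. Hence $\inf_c\|\delta^\alpha-c\|_{L^q(U_i)}\gtrsim\epsilon_i^d$. Poincaré's inequality for $F$ now gives
$$\epsilon_i^{d-1}m_i\lesssim\|\nabla F\|_{L^q(U_i)}+o_i .$$
Summing $q$-th powers yields $\mathcal N\lesssim\|\nabla F\|_q+\|\nabla f\|_1$. ∎

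## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[AP1] J. M. Aldaz, J. Pérez Lázaro, Functions of bounded variation, the derivative of the one dimensional maximal function, and applications to inequalities, *Trans. Amer. Math. Soc.* 359 (2007).

[AP2] J. M. Aldaz, J. Pérez Lázaro, Regularity of the Hardy–Littlewood maximal operator on block decreasing functions, *Studia Math.* 194 (2009).

[CKN] J. Cheeger, B. Kleiner, A. Naor, Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$, *Acta Math.* 207 (2011).

[CW] E. Carneiro, J. Weigt, On the variation and asymptotics of maximal functions, arXiv:2610.18544.

[HO] P. Hajłasz, J. Onninen, On boundedness of maximal functions in Sobolev spaces, *Ann. Acad. Sci. Fenn. Math.* 29 (2004).

[Ki] J. Kinnunen, The Hardy–Littlewood maximal function of a Sobolev function, *Israel J. Math.* 100 (1997).

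[KL] J. Kinnunen, P. Lindqvist, The derivative of the maximal function, *J. Reine Angew. Math.* 503 (1998).

[Ku] O. Kurka, On the variation of the Hardy–Littlewood maximal function, *Ann. Acad. Sci. Fenn. Math.* 40 (2015).

[Lo] Z. Long, Endpoint gradient bounds for centered convex maximal operators and probability kernels, arXiv:2610.35760.

[Lu] H. Luiro, The variation of the maximal function of a radial function, *Ark. Mat.* 56 (2018).

[OAI] OpenAI, An endpoint gradient bound for the centered disk maximal operator, preprint, September 2026, github.com/openai/math.

[RSW] J. P. G. Ramos, O. Saari, J. Weigt, Weak differentiability for fractional maximal functions of general $L^p$ functions on domains, arXiv:1909.04375.

[Ta] H. Tanaka, A remark on the derivative of the one-dimensional Hardy–Littlewood maximal function, *Bull. Austral. Math. Soc.* 65 (2002).

[W1] J. Weigt, Variation of the uncentered maximal characteristic function, arXiv:2004.10485.

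[W2] J. Weigt, The variation of the uncentered maximal operator with respect to cubes, arXiv:2109.10747.

[W3] J. Weigt, Endpoint Sobolev bounds for fractional Hardy–Littlewood maximal operators, arXiv:2010.05561.
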